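\documentclass{amsart}
\usepackage{amssymb,amsthm,a4wide}
\usepackage[utf8]{inputenc}

\newcommand{\CP}{\mathbb{C}P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{con}{Convention}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{exmp}{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[Spectral rigidity of $\CP(n)$ and of rank one symmetric spaces]{One spectrum determines $\CP(n)$ among Kähler manifolds, and two spectra determine every compact rank one symmetric space}
\author{Claude}
\date{Autonomous unpublished manuscript}

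\begin{document}

\begin{abstract}
The spectrum of a closed Riemannian manifold is the sequence of eigenvalues of its Laplacian on functions. We prove that a Kähler manifold with the spectrum of the Fubini-Study metric is $(\CP(n),g_{FS})$. Tanno showed this in 1973 for $n\le 6$; our proof works for every $n$. We also prove that every compact rank one symmetric space is determined, among all closed Riemannian manifolds, by its spectra on functions and on $1$-forms, and that for $\CP(2)$ the spectrum on functions suffices. The main tool is a pair of inequalities between the curvature and the Morse index of a metric with periodic geodesic flow. Additional results concern Sasakian manifolds and the spectrum on $p$-forms.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Isospectral manifolds}

Let $(M,g)$ be a Riemannian manifold of dimension $m\ge 2$.

\begin{con}
The manifold $M$ is closed and connected. We write $R$, $\Ric$ and $s$ for the curvature tensor, the Ricci tensor and the scalar curvature, and $|R|^2=R_{ijkl}R^{ijkl}$. The mean value of a function $f$, on $M$ or on the unit tangent bundle $SM$ with its Liouville measure, is $\av f$. The geodesic flow is $\varphi^t:SM\to SM$. For $v\in SM$, the Jacobi operator $R_v=R(\cdot,v)v$ acts on $v^\perp$.
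\end{con}

\begin{defn}
$\Spec^p(M)$ is the sequence of eigenvalues, with multiplicities, of the Hodge Laplacian on $p$-forms. Two manifolds with the same $\Spec^0$ are called \emph{isospectral}.
\end{defn}

We will compare $M$ with the following spaces, see \cite{Besse} for their properties.

\begin{exmp}\label{ex:models}
The \emph{compact rank one symmetric spaces} $M_0$ are, up to scale,
\begin{itemize}
\item $S^m$ and $\mathbb RP(m)$ with curvature $1$; here we put $k=0$;
\item $\CP(n)$ and $\mathbb HP(n)$ with $n\ge2$, and $\mathbb OP(2)$, with sectional curvature between $1$ and $4$; here $(m,k)=(2n,1)$, $(4n,3)$ and $(16,7)$ respectively.
\end{itemize}
We always use these normalizations. In particular, the Fubini-Study metric $g_{FS}$ has holomorphic sectional curvature $4$. Every Jacobi operator of $M_0$ has the eigenvalue $4$ with multiplicity $k$ and the eigenvalue $1$ with multiplicity $m-1-k$. The eigenvalues of the Laplacian on functions are
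\begin{equation}\label{eq:spec}
(j+\rho)^2-\rho^2,\qquad \rho=\tfrac12(m-1+k),
\end{equation}
where $j=0,1,2,\dots$ for the sphere, and $j=0,2,4,\dots$ for the projective spaces.
\end{exmp}

\subsection{Heat invariants}

The classical way to extract geometry from a spectrum is the following expansion.

\begin{thm}[\cite{BGM,Patodi}]\label{thm:heat}
As $t\to0^+$,
$$
\sum_{\lambda\in\Spec^p(M)}e^{-t\lambda}=\binom mp\frac{\Vol(M)}{(4\pi t)^{m/2}}
\Bigl(1+\bigl(\tfrac16-x\bigr)\av{s}t+\av{\alpha|R|^2+\beta|\Ric|^2+\gamma s^2}t^2+O(t^3)\Bigr).
$$
Here $x=\frac{p(m-p)}{m(m-1)}$, $y=\frac{p(p-1)(m-p)(m-p-1)}{m(m-1)(m-2)(m-3)}$ (with $y=0$ unless $2\le p\le m-2$), and
$$
\alpha=\tfrac1{180}-\tfrac x{12}+\tfrac y2,\qquad
\beta=-\tfrac1{180}+\tfrac x2-2y,\qquad
\gamma=\tfrac1{72}-\tfrac x6+\tfrac y2 .
$$
\end{thm}

Suppose that $M$ is isospectral to one of the spaces $M_0$. Then they have the same dimension, the same volume and the same $\av s$. We set
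\begin{equation}\label{eq:XYZ}
X=\av{\bigl|\Ric-\tfrac{\av s}{m}g\bigr|^2},\qquad Y=\av{(s-\av s)^2},\qquad Z=\av{|R|^2}-|R_{M_0}|^2 .
\end{equation}
Since $M_0$ is Einstein, $X$ and $Y$ are the amounts by which $\av{|\Ric|^2}$ and $\av{s^2}$ exceed their values on $M_0$. For $p=0$, the coefficient of $t^2$ in Theorem~\ref{thm:heat} gives
\begin{equation}\label{eq:a2}
Z=X-\tfrac52Y .
\end{equation}

\subsection{Main results}

\begin{thm}\label{thm:kahler}
Let $(M,g,J)$ be a closed connected Kähler manifold isospectral to $(\CP(n),g_{FS})$, $n\ge1$. Then $(M,g,J)$ is holomorphically isometric to $(\CP(n),g_{FS},J_{standard})$.
\end{thm}

In the next theorem, $M$ carries no structure other than its metric.

\begin{thm}\label{thm:main}
Let $M_0$ be a compact rank one symmetric space, and let $M$ be a closed connected Riemannian manifold isospectral to $M_0$. Then $M$ is isometric to $M_0$ in each of the following cases:
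\begin{itemize}
\item[(a)] $\Spec^1(M)=\Spec^1(M_0)$;
\item[(b)] $M$ is Einstein;
\item[(c)] $M_0=\CP(2)$.
\end{itemize}
\end{thm}

Both theorems will be derived from one inequality.

\begin{thm}\label{thm:key}
Let $M$ be a closed connected Riemannian manifold isospectral to a compact rank one symmetric space $M_0$. If the numbers \eqref{eq:XYZ} satisfy $X\le\frac32Y$, then $M$ is isometric to $M_0$.
\end{thm}

\subsection{On the assumptions}

We assume nothing about the topology of $M$, the sign of its curvature, or the distance from $g$ to the standard metric.

The choice of $M_0$ matters. There are non-isometric lens spaces with the same $\Spec^p$ for all $p$ \cite{LMR}. On spheres of dimension at least $8$, there are families of isospectral non-isometric metrics arbitrarily close to the round one \cite{Gordon}.

We do not know whether the conditions (a), (b), (c) can be dropped altogether. For $S^m$ with $m\ge7$ this is a well-known open question, and we do not settle it. Theorem~\ref{thm:key} shows that a counterexample, for any $M_0$, must satisfy $X>\frac32Y$.

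\subsection{History, motivation, and a first application}

\subsubsection{History and motivation}

Whether the simplest Riemannian manifolds are determined by their spectra is one of the oldest questions of spectral geometry, see \cite{BGM}. Tanno \cite{Tanno73} proved that $\Spec^0$ determines $S^m$ for $m\le6$, and that it determines $\CP(n)$ among Kähler manifolds for $n\le6$. The dimension bounds come from the negative sign of $|\Ric|^2$ in the heat coefficient.

Later work on $\CP(n)$ used spectra on forms, or assumed that $c_1(M)$ is proportional to the Kähler class, see \cite{GS,CV,Li}. In particular, Li \cite{Li} proved that for even $p>0$, $\Spec^p$ determines $\CP(n)$ among Kähler manifolds, with at most two exceptional $n$ for each $p$. To our knowledge, the original case $p=0$ was open for $n\ge7$. Theorem~\ref{thm:kahler} settles it.

For $S^m$ and $\mathbb RP(m)$, parts (a) and (b) of Theorem~\ref{thm:main} are classical, see \cite{Patodi,Tanno73}. The heat coefficients show that $M$ is Einstein and determine $\av{|R|^2}$, and this value forces the Weyl tensor to vanish. For $\CP(n)$, $\mathbb HP(n)$ and $\mathbb OP(2)$ the same argument only yields the $L^2$-norm of a non-zero Weyl tensor. Earlier results for these spaces therefore restrict the competitors, for example to Kähler manifolds or to homogeneous metrics \cite{BLP}. To our knowledge, it was not known that they are determined among all Riemannian manifolds even by all the spectra $\Spec^0,\dots,\Spec^m$ together.

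We supplement the heat coefficients by the theorem of Duistermaat and Guillemin \cite{DG} that clustering of the eigenvalues forces the geodesic flow to be periodic. Zelditch \cite{Zelditch} used it in a related way to obtain rigidity results for real projective spaces and for surfaces of revolution. For $\CP(n)$, $\mathbb HP(n)$ and $\mathbb OP(2)$ the closed geodesics have positive Morse index. The new step is to control this index and to turn it into a sharp curvature inequality.

\subsubsection{First application: $h$-projective equivalence}

Our starting point was the paper of Fedorova, Kiosak, Matveev and Rosemann \cite{FKMR}. They proved that a closed Kähler manifold with degree of mobility at least three is homothetic to $\CP(n)$, unless all metrics $h$-projectively equivalent to the given one are affinely equivalent to it. Their proof passes through Tanno's equation \cite{Tanno78}
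\begin{equation}\label{eq:tanno}
f_{,ijk}=\kappa\,(2f_{,k}g_{ij}+f_{,i}g_{jk}+f_{,j}g_{ik}-\bar f_{,i}J_{jk}-\bar f_{,j}J_{ik}),
\qquad \bar f_{,i}=J^{a}_{\ i}f_{,a},
\end{equation}
which is satisfied by the first eigenfunctions of $\CP(n)$. They name spectral geometry among the subjects where Kähler analogues of the real theory should be expected. Combining their Theorems 2 and 4 with Theorem~\ref{thm:kahler}, we see that their rigidity condition can be read off from the eigenvalues.

\begin{cor}
For a closed connected Kähler manifold with positive definite metric and of complex dimension $n\ge2$, the following are equivalent:
\begin{itemize}
\item its degree of mobility is at least three, and it admits an $h$-projective equivalence that is not affine;
\item equation \eqref{eq:tanno} has a non-constant solution for some constant $\kappa$;
\item its spectrum is proportional to that of $(\CP(n),g_{FS})$.
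\end{itemize}
\end{cor}

\subsection{Additional results: Sasakian manifolds and the spectrum on $p$-forms}

The same method applies to odd-dimensional spheres, and it extends the theorem of Li to odd degrees.

\begin{thm}\label{thm:sasaki}
A closed connected Sasakian manifold isospectral to the unit sphere $S^{2n+1}$ is isometric to it.
\end{thm}

\begin{thm}\label{thm:forms}
Assume that $p=1$ and $n\ge8$, or that $3\le p\le 2n-3$ and $3p(2n-p)\ne n(2n-1)$. Then a closed connected Kähler manifold with $\Spec^p(M)=\Spec^p(\CP(n))$ is holomorphically isometric to $\CP(n)$.
\end{thm}

\subsection{Plan of the proof}

\begin{itemize}
\item In Section~\ref{sec:periodic} we recall why the geodesic flow of $M$ is periodic, and collect the topological consequences.
\item In Section~\ref{sec:index} we prove two inequalities for a metric with periodic geodesic flow. The first bounds the Morse index of the closed geodesics by the $L^2$-norm of $R_v-\Id$. The second bounds this norm from below once the index is bounded, with equality only for locally symmetric metrics.
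\item In Section~\ref{sec:key} we show that $X\le\frac32Y$ forces equality in the second inequality. This proves Theorem~\ref{thm:key}.
\item In Section~\ref{sec:main} we verify $X\le\frac32Y$ under the assumptions of Theorems~\ref{thm:kahler} and~\ref{thm:main}. Section~\ref{sec:add} contains the proofs of Theorems~\ref{thm:sasaki} and~\ref{thm:forms}.
\end{itemize}

\section{The geodesic flow is periodic}\label{sec:periodic}

\subsection{Clustering of the eigenvalues}

The following lemma is essentially due to \cite{DG}. We include the short proof.

\begin{lem}\label{lem:periodic}
Let $L>0$ and $b\in\mathbb R$. Suppose that the distance from $\frac{L}{2\pi}\sqrt\lambda-b$ to $\Z$ tends to zero as $\lambda\to\infty$ in $\Spec^p(M)$. Then $\varphi^L$ is the identity.
\end{lem}

\begin{proof}
Let $\Delta$ be the Laplacian on $p$-forms and $U=\exp(iL\sqrt\Delta)$. By assumption, $U-e^{2\pi ib}\Id$ is compact. Take $f\in C^\infty(SM)$ and a pseudodifferential operator $F$ of order zero with principal symbol $f\cdot\Id$. Then $UFU^{-1}-F$ is compact. By Egorov's theorem \cite{Taylor}, it is a pseudodifferential operator of order zero with principal symbol $(f\circ\varphi^L-f)\Id$. The principal symbol of a compact operator of order zero vanishes. Thus $f\circ\varphi^L=f$ for every $f$.
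\end{proof}

The square root of \eqref{eq:spec} is $j+\rho+O(1/j)$, so we obtain

\begin{cor}\label{cor:periodic}
If $M$ is isospectral to $S^m$, then $\varphi^{2\pi}$ is the identity. If $M$ is isospectral to one of the projective spaces of Example~\ref{ex:models}, then $\varphi^\pi$ is the identity.
\end{cor}

We do not claim that all geodesics have the same minimal period, and we will not need it.

\subsection{Topology of a manifold with periodic geodesic flow}

We use the following form of the Bott-Samelson theorem, due to Bérard-Bergery.

\begin{thm}[{\cite{BB}, \cite[Theorem 7.37]{Besse}}]\label{thm:BB}
If the geodesic flow of $M$ is periodic, then $\pi_1(M)$ is finite, and the rational cohomology ring of the universal cover $\tilde M$ has one generator:
$$
H^*(\tilde M;\Q)=\Q[z]/(z^{r+1}),\qquad \deg z=d,\qquad m=rd .
$$
\end{thm}

If $r\ge2$, then $d$ is even. Since $H^*(M;\Q)$ injects into $H^*(\tilde M;\Q)$, we get

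\begin{cor}\label{cor:b2}
If the geodesic flow is periodic, then $b_2(M)\le1$. If in addition $m$ is odd, then $b_2(M)=0$.
\end{cor}

\subsection{The index}

From here to the end of Section~\ref{sec:index} we assume that $\varphi^\pi$ is the identity. For $v\in SM$ we put
$$
V_v=R_v-\Id .
$$
Let $V_v(t)$ be the operator $V_{\varphi^t(v)}$, carried back to $v^\perp$ by parallel transport along the geodesic. We write $|V|$ for the Hilbert-Schmidt norm. In a parallel frame, the index form of the geodesic segment of length $\pi$ with initial velocity $v$ is
\begin{equation}\label{eq:Q}
Q_v(W)=\int_0^\pi\bigl(|W'|^2-|W|^2-g(V_v(t)W,W)\bigr)\,dt,\qquad W\in H^1_0([0,\pi],v^\perp).
\end{equation}
All geodesics issuing from a point return to it at time $\pi$. Hence the nullity of $Q_v$ is $m-1$ for every $v$. The eigenvalues of $Q_v$ depend continuously on $v$, and $SM$ is connected. Therefore the index of $Q_v$ does not depend on $v$. We denote it by $\ind$.

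The next lemma uses Morse theory in the same way as the proof of the Bott-Samelson theorem.

\begin{lem}\label{lem:gap}
Suppose $1\le\ind\le m-2$. Then, in the notation of Theorem~\ref{thm:BB}, $r\ge2$ and $\ind\le d-1$. In particular, $\ind\le\frac m2-1$.
\end{lem}

\begin{proof}
Choose two distinct points of $M$ that are not conjugate along any geodesic. No geodesic joining them has length $\pi$. By the Morse index theorem, those of length less than $\pi$ have index at most $\ind$, and those of length greater than $\pi$ have index at least $\ind+m-1$. The space of paths joining the two points has the homotopy type of a CW-complex with one cell for each geodesic, whose dimension is the index \cite[Theorem 17.3]{Milnor}. Each component of this space is homotopy equivalent to the loop space $\Omega\tilde M$. Thus
\begin{equation}\label{eq:gap}
H_j(\Omega\tilde M;\Q)=0\qquad\text{for }\ \ind<j<\ind+m-1 .
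\end{equation}

By the Cartan-Serre theorem, $\pi_{j+1}(\tilde M)\otimes\Q$ injects into $H_j(\Omega\tilde M;\Q)$, see \cite{FHT}. If $r=1$, then $\pi_m(\tilde M)\otimes\Q\ne0$. This contradicts \eqref{eq:gap} with $j=m-1$. So $r\ge2$. The minimal model of $\tilde M$ then has a generator of degree $m+d-1$, whose differential is $z^{r+1}$. Hence $H_{m+d-2}(\Omega\tilde M;\Q)\ne0$. Since $m+d-2>\ind$, \eqref{eq:gap} gives $m+d-2\ge\ind+m-1$.
\end{proof}

\section{Two inequalities between the index and the curvature}\label{sec:index}

The Liouville measure is invariant under the geodesic flow. Therefore, for every continuous function $f$ on $SM$ and every integer $j\ge1$,
\begin{equation}\label{eq:liouville}
\av{\frac2\pi\int_0^\pi\sin^2(jt)\,f(\varphi^t(v))\,dt}=\av f .
\end{equation}

\subsection{The curvature bounds the index}

We apply the Birman-Schwinger principle (see \cite[\S XIII.3]{RS}) on the orthogonal complement of the lowest Fourier mode, and average the result over $SM$.

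\begin{lem}\label{lem:upper}
$\ind\le\frac{27}{200}\av{|V|^2}$.
\end{lem}

\begin{proof}
Fix $v$ and an orthonormal basis $e_1,\dots,e_{m-1}$ of $v^\perp$. The fields $\psi_{ja}=\sqrt{2/\pi}\,\sin(jt)\,e_a$ with $j\ge1$ form an orthonormal basis of $L^2([0,\pi],v^\perp)$. Let $V_{ja,lb}$ be the matrix of multiplication by $V_v(t)$ in this basis.

The form $Q_v$ is non-positive on a subspace of dimension $\ind+m-1$. Its elements orthogonal to $\psi_{1,1},\dots,\psi_{1,m-1}$ form a subspace $E$ with $\dim E\ge\ind$. We write $W\in E$ as
$$
W=\sum_{j\ge2}\sum_a\frac{c_{ja}}{\sqrt{j^2-1}}\,\psi_{ja}.
$$
Then \eqref{eq:Q} reads
$$
Q_v(W)=\sum c_{ja}^2-\sum K_{ja,lb}\,c_{ja}c_{lb},\qquad
K_{ja,lb}=\frac{V_{ja,lb}}{\sqrt{(j^2-1)(l^2-1)}},\qquad j,l\ge2 .
$$
The symmetric operator $K$ is compact, and $K\ge1$ on a subspace of dimension at least $\ind$. So it has at least $\ind$ eigenvalues that are $\ge1$, and $\ind\le\sum K_{ja,lb}^2$. We now use
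$$
\frac{2}{(j^2-1)(l^2-1)}\le\frac1{(j^2-1)^2}+\frac1{(l^2-1)^2},
$$
the symmetry of the matrix $V_{ja,lb}$, and Bessel's inequality. This gives
$$
\ind\le\sum_{j\ge2}\sum_a\frac{\|V_v\psi_{ja}\|_{L^2}^2}{(j^2-1)^2}
=\sum_{j\ge2}\frac1{(j^2-1)^2}\cdot\frac2\pi\int_0^\pi\sin^2(jt)\,|V_v(t)|^2\,dt .
$$
It remains to average over $v$ using \eqref{eq:liouville}, and to note that
$$
\sum_{j\ge2}\frac1{(j^2-1)^2}=\frac{\pi^2}{12}-\frac{11}{16}=0.13496\ldots<\frac{27}{200}. \qedhere
$$
\end{proof}

\subsection{The index bounds the curvature}

The test fields in the next proof go back to Green \cite{Green}, whose argument covers index zero.

\begin{lem}\label{lem:lower}
Let $k$ be an integer with $\ind\le k\le m-1$. Then
\begin{equation}\label{eq:lower}
\av{|V|^2}\ge6\av{\tr V}-9k .
\end{equation}
If equality holds, then $M$ is locally symmetric, and every $R_v$ has the eigenvalue $4$ with multiplicity $k$ and the eigenvalue $1$ with multiplicity $m-1-k$. Moreover, if $\ind=0$, then $\av{\tr V}\le0$.
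\end{lem}

\begin{proof}
Consider the symmetric operator
$$
\bar V_v=\frac2\pi\int_0^\pi\sin^2(t)\,V_v(t)\,dt
$$
on $v^\perp$. For $e\in v^\perp$, \eqref{eq:Q} gives $Q_v(\sin(t)\,e)=-\frac\pi2\,g(\bar V_ve,e)$. Hence $\bar V_v$ has at most $\ind$ positive eigenvalues. By \eqref{eq:liouville} we have $\av{\tr\bar V}=\av{\tr V}$, and the last assertion follows.

Let $P_v$ be the orthogonal projector onto the span of $k$ eigenvectors of $\bar V_v$ with the largest eigenvalues. The remaining eigenvalues are non-positive, so $\tr(P_v\bar V_v)\ge\tr\bar V_v$. Consequently,
\begin{equation}\label{eq:square}
0\le\frac2\pi\int_0^\pi\sin^2(t)\,|V_v(t)-3P_v|^2\,dt
\le\frac2\pi\int_0^\pi\sin^2(t)\,|V_v(t)|^2\,dt-6\tr\bar V_v+9k .
\end{equation}
The right-hand side is a continuous function of $v$. By \eqref{eq:liouville}, its mean value is $\av{|V|^2}-6\av{\tr V}+9k$. This proves \eqref{eq:lower}.

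If equality holds, the right-hand side of \eqref{eq:square} vanishes for every $v$. Then $V_v(t)=3P_v$ for all $v$ and all $t\in[0,\pi]$. So the Jacobi operators have the stated eigenvalues, and they are parallel along every geodesic. In a parallel frame, the Jacobi equation thus has constant coefficients, and its solutions vanishing at $t=0$ are odd functions of $t$. This means that the local geodesic symmetries are isometries, i.e., $M$ is locally symmetric.
\end{proof}

\section{If $X\le\frac32Y$, the manifold is symmetric: proof of Theorem~\ref{thm:key}}\label{sec:key}

\subsection{The first two moments of the Jacobi operator}

\begin{lem}\label{lem:moments}
If $M$ is isospectral to $M_0$, and $k$ is as in Example~\ref{ex:models}, then
$$
\av{\tr V}=3k,\qquad \av{|V|^2}=9k+\frac{5}{2m(m+2)}\Bigl(X-\frac32Y\Bigr).
$$
\end{lem}

\begin{proof}
Over the unit sphere of a tangent space, the mean of $v^iv^j$ is $\delta^{ij}/m$, and the mean of $v^iv^jv^av^b$ is
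$$
\frac{\delta^{ij}\delta^{ab}+\delta^{ia}\delta^{jb}+\delta^{ib}\delta^{ja}}{m(m+2)} .
$$
By the first Bianchi identity, $R_{aijb}R^{ajib}=\frac12|R|^2$. Hence, on every closed Riemannian manifold,
$$
\av{\tr R_v}=\frac{\av s}m,\qquad \av{|R_v|^2}=\frac{\av{|\Ric|^2+\frac32|R|^2}}{m(m+2)} .
$$
So $\av{\tr V}$ has the same value on $M$ as on $M_0$, where it is $3k$. The value of $\av{|V|^2}=\av{|R_v|^2}-2\av{\tr R_v}+m-1$ on $M_0$ is $9k$, and its value on $M$ exceeds this by $(X+\frac32Z)/(m(m+2))$. By \eqref{eq:a2}, $X+\frac32Z=\frac52(X-\frac32Y)$.
\end{proof}

\subsection{Last step in the proof of Theorem~\ref{thm:key}}

Assume $X\le\frac32Y$. By Lemma~\ref{lem:moments},
\begin{equation}\label{eq:bounds}
\av{\tr V}=3k,\qquad\av{|V|^2}\le9k .
\end{equation}

If $k=0$, then $V\equiv0$, so $M$ has constant curvature $1$. Comparing the volumes, we see that $|\pi_1(M)|=1$ if $M_0=S^m$, and $|\pi_1(M)|=2$ if $M_0=\mathbb RP(m)$. The only orthogonal involution acting freely on $S^m$ is the antipodal map, so $M$ is isometric to $M_0$.

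Let $k\in\{1,3,7\}$. By Corollary~\ref{cor:periodic}, $\varphi^\pi$ is the identity. Lemma~\ref{lem:upper} and \eqref{eq:bounds} give
$$
\ind\le1.215\,k .
$$
For $k=1$ and $k=3$ this means $\ind\le k$. For $k=7$ it means $\ind\le8$. But in this case $m=16$, and Lemma~\ref{lem:gap} excludes $\ind=8$. So $\ind\le k$ in all cases.

By Lemma~\ref{lem:lower}, $\av{|V|^2}\ge18k-9k=9k$. In view of \eqref{eq:bounds}, equality holds. Hence $M$ is locally symmetric, and its Jacobi operators have the same eigenvalues as those of $M_0$. The universal cover of $M$ is then a symmetric space of positive curvature, that is, a compact rank one symmetric space. The numbers $m$ and $k$ identify it as $M_0$. Since $\Vol(M)=\Vol(M_0)$, the covering is trivial. Theorem~\ref{thm:key} is proved.

\begin{rem}
We used only the clustering of the eigenvalues and the first three heat coefficients. For $m\ge3$, both are retained under the weaker assumption $\lambda_j(M)=\lambda_j(M_0)+o(1/\lambda_j(M_0))$ as $j\to\infty$, because the heat traces then differ by $o(t^{2-m/2})$. So Theorem~\ref{thm:key} also holds under this assumption.
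\end{rem}

\section{Proof of Theorems~\ref{thm:kahler} and~\ref{thm:main}}\label{sec:main}

\subsection{Kähler manifolds}

The following identity is a special case of the formulas of Apte \cite{Apte}. Its use in spectral geometry, under the assumption that $c_1(M)$ is proportional to the Kähler class, is well known, see \cite{CV,Li}. In our situation this assumption comes from the geodesic flow.

\begin{lem}\label{lem:apte}
On a closed Kähler manifold with $b_2(M)=1$, we have $X=\frac12Y$.
\end{lem}

\begin{proof}
Let $m=2n$. For $n=1$ the identity holds pointwise, so let $n\ge2$. Denote by $\omega$ the Kähler form and by $\theta$ the real $(1,1)$-form corresponding to $\Ric-\frac{\av s}{m}g$. Its eigenvalues $\theta_1,\dots,\theta_n$ with respect to $\omega$ satisfy
$$
\sum\theta_i=\tfrac12(s-\av s),\qquad \sum\theta_i^2=\tfrac12\bigl|\Ric-\tfrac{\av s}{m}g\bigr|^2 .
$$
The form $\theta$ is closed and $\int_M\theta\wedge\omega^{n-1}=0$. Since $b_2(M)=1$, it is exact. Therefore
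\begin{equation}\label{eq:apte}
0=n(n-1)\int_M\theta^2\wedge\omega^{n-2}=\int_M\Bigl(\bigl(\textstyle\sum\theta_i\bigr)^2-\sum\theta_i^2\Bigr)\omega^n ,
\end{equation}
which says $\frac14Y=\frac12X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kahler}]
For $n=1$ we first rescale, so that $\CP(1)$ becomes the unit sphere. By Corollaries~\ref{cor:periodic} and~\ref{cor:b2}, $b_2(M)\le1$. The Kähler class is non-zero, so $b_2(M)=1$. By Lemma~\ref{lem:apte}, $X=\frac12Y\le\frac32Y$, and by Theorem~\ref{thm:key}, $M$ is isometric to $\CP(n)$. The only parallel orthogonal complex structures on $\CP(n)$ are $\pm J_{standard}$, and complex conjugation is an isometry interchanging them. So the isometry can be chosen holomorphic.
\end{proof}

\subsection{Einstein manifolds and the spectrum on $1$-forms}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a) and (b)]
If $M$ is Einstein, then $X=Y/m\le\frac32Y$, and Theorem~\ref{thm:key} gives (b).

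Assume (a). For $p=1$ we have $x=1/m$ and $y=0$ in Theorem~\ref{thm:heat}. Subtracting the coefficients of $t^2$ for $p=1$ and $p=0$, we obtain
$$
-\tfrac1{12}Z+\tfrac12X-\tfrac16Y=0 .
$$
By \eqref{eq:a2}, this is $10X+Y=0$. Hence $X=Y=0$, and Theorem~\ref{thm:key} applies.
\end{proof}

\subsection{The complex projective plane}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
Here $m=4$, $k=1$ and $\Vol(M)=\pi^2/2$. We apply the Chern-Gauss-Bonnet formula
$$
\int_M\bigl(|R|^2-4|\Ric|^2+s^2\bigr)=32\pi^2\chi(M)
$$
to $M$ and to $\CP(2)$, and obtain $Z-4X+Y=64(\chi(M)-3)$. By \eqref{eq:a2},
\begin{equation}\label{eq:GB}
3X+\tfrac32Y=64\,(3-\chi(M)).
\end{equation}
We will show that $\chi(M)=3$. Then $X=Y=0$, and Theorem~\ref{thm:key} applies.

By Corollary~\ref{cor:periodic}, $\varphi^\pi$ is the identity. By Theorem~\ref{thm:BB}, $\chi(\tilde M)=r+1>0$, so $\chi(M)\ge1$. Now \eqref{eq:GB} gives $X\le\frac{128}3$, and Lemma~\ref{lem:moments} gives
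$$
\av{|V|^2}\le9+\frac5{48}\cdot\frac{128}3=\frac{121}9 .
$$
By Lemma~\ref{lem:upper}, $\ind\le1.815$. On the other hand $\av{\tr V}=3>0$, so $\ind\ne0$ by Lemma~\ref{lem:lower}. Thus $\ind=1$.

By Lemma~\ref{lem:gap}, $r\ge2$. Hence $r=d=2$ and $\chi(\tilde M)=3$, so $\pi_1(M)$ has order $1$ or $3$. In both cases $M$ is orientable with $b_1(M)=b_3(M)=0$, which implies $\chi(M)\ge2$. Since $\chi(M)$ divides $3$, we conclude that $\chi(M)=3$.
\end{proof}

\section{Proof of Theorems~\ref{thm:sasaki} and~\ref{thm:forms}}\label{sec:add}

\subsection{Sasakian manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:sasaki}]
Let $\eta$ be the contact form and $\xi$ the Reeb field. Let $g^T$, $\omega^T$ and $\Ric^T$ be the transverse metric, Kähler form and Ricci tensor. The standard curvature identities \cite[Chapter 7]{BG} say that $\Ric(\xi,\cdot)=2n\,\eta$, and that $\Ric=\Ric^T-2g^T$ on $\ker\eta$. Since $\av s=2n(2n+1)$, it follows that
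$$
\Ric-\tfrac{\av s}{m}g=\Ric^T-(2n+2)g^T .
$$
Let $\theta$ be the closed basic $(1,1)$-form corresponding to this tensor. For $n=1$ we have $X=\frac12Y$ pointwise, so let $n\ge2$.

By Corollaries~\ref{cor:periodic} and~\ref{cor:b2}, $b_2(M)=0$. By the Gysin sequence of the Reeb foliation \cite[Chapter 7]{BG}, the second basic cohomology group is then spanned by $[\omega^T]$. As $\int_M\theta\wedge(\omega^T)^{n-1}\wedge\eta=0$, the form $\theta$ is the differential of a basic $1$-form. By Stokes' theorem, $\int_M\theta^2\wedge(\omega^T)^{n-2}\wedge\eta=0$. As in \eqref{eq:apte}, this means $X=\frac12Y$. In both cases Theorem~\ref{thm:key} applies.
\end{proof}

\subsection{The spectrum on $p$-forms}

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
By \cite{IT}, every eigenvalue of $\CP(n)$ on forms can be written as $j^2+c$, where $j\in\Z$ and $c$ belongs to a finite set. By Lemma~\ref{lem:periodic}, $\varphi^{2\pi}$ is the identity on $SM$. Hence $b_2(M)=1$ by Corollary~\ref{cor:b2}, and $X=\frac12Y$ by Lemma~\ref{lem:apte}.

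Our assumptions imply $x\ne\frac16$. By Theorem~\ref{thm:heat}, $M$ and $\CP(n)$ have the same dimension $m=2n$ and the same $\av s$, and
$$
\alpha Z+\beta X+\gamma Y=0 .
$$
Let $B$ be the Bochner tensor of $M$. It satisfies \cite{Tanno73}
$$
|R|^2=|B|^2+\frac8{n+2}|\Ric|^2-\frac2{(n+1)(n+2)}s^2 ,
$$
and it vanishes for $\CP(n)$. So $Z=\av{|B|^2}+(1-q)Y$, where $q=\frac{n(n-1)}{(n+1)(n+2)}$. Since $\alpha+\frac12\beta+\gamma=\frac1{60}$, we obtain
\begin{equation}\label{eq:forms}
\alpha\av{|B|^2}+\bigl(\tfrac1{60}-q\alpha\bigr)Y=0 .
\end{equation}
Let us show that both coefficients are positive. Note that $n\ge3$.

If $p=1$, then $\alpha=\frac1{180}-\frac1{12m}>0$, because $m\ge16$. Otherwise we may assume $3\le p\le n$, since $\alpha$ is invariant under $p\mapsto m-p$. Then
$$
\frac y{x^2}=\Bigl(1-\frac1p\Bigr)\Bigl(1-\frac1{m-p}\Bigr)\frac{m(m-1)}{(m-2)(m-3)}\ge\frac23\cdot\frac{m-1}{m-3}>\frac23 .
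$$
Hence $\alpha>\frac1{180}-\frac x{12}+\frac{x^2}3$. This polynomial has negative discriminant, so $\alpha>0$.

Next, $\alpha$ is a convex quadratic function of $\tau=p(m-p)\in[0,n^2]$. It suffices to check $\alpha<\frac1{60q}$ at the endpoints. At $\tau=0$ this is clear. At $\tau=n^2$ we have $x>\frac14$ and $y=\frac{n(n-1)}{4(2n-1)(2n-3)}$. Using $(2n-1)(2n-3)\ge2n(n-1)$, we get
$$
\alpha<\frac{23}{1440}+\frac{4n-3}{32(2n-1)(2n-3)}<\frac1{60}+\frac{4n+2}{60\,n(n-1)}=\frac1{60q}.
$$

Now \eqref{eq:forms} gives $B=0$ and $Y=0$, and hence $X=0$. A Bochner-flat Kähler-Einstein metric has constant holomorphic sectional curvature, and the value of $\av s$ shows that this constant is $4$. So $M$ is holomorphically isometric to $\CP(n)$.
\end{proof}

\end{document}
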